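\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\title{A derivation of the chiral random matrix ensembles\\ from lattice gauge theory at large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Averages of ratios of characteristic polynomials over the chiral ensembles have a determinantal or Pfaffian form. They are believed to describe the small eigenvalues of the Dirac operator in a gauge theory whenever chiral symmetry is broken. We prove this for the staggered Dirac operator on a fixed lattice with gauge group ${\rm SO}(N)$, ${\rm SU}(N)$ or ${\rm Sp}(N)$, in the limit $N\to\infty$. The coupling is arbitrary and light dynamical quarks are allowed. If the Banks--Casher condensate is positive, then the smallest eigenvalues and the averages of ratios agree asymptotically with those of the chiral Gaussian ensemble with $\beta=1$, $2$ or $4$, and the condensate fixes the scale. We also prove that the condensate is positive at strong coupling.
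\end{abstract}

\section{Introduction}\label{sec1}

Averages of ratios of characteristic polynomials generate the eigenvalue correlations of a random matrix. For orthogonal and unitary-symplectic symmetry they are Pfaffians \cite{BS}. Kieburg and Guhr \cite{KG} traced this structure back to the factorization of the eigenvalue density and obtained it for a long list of ensembles. The chiral ensembles are on that list because of Quantum Chromodynamics (QCD), where such averages play the role of partition functions with sea and valence quarks.

The link to QCD is a conjecture of Shuryak and Verbaarschot \cite{SV,Ver,VW}. If chiral symmetry is spontaneously broken, the Dirac eigenvalues closest to zero should be distributed like those of a chiral Gaussian ensemble. The only parameter should be the condensate, which is the macroscopic density of states at zero \cite{BC}. Lattice simulations confirm this \cite{BMSVW}, also on a fixed lattice with many colours \cite{NN}. The theoretical derivations either start from the chiral Lagrangian \cite{DOTV,BA} or discard massive modes in a sigma model at infinite coupling \cite{AS}. They are not proofs. The Dirac operator has no factorizing eigenvalue density, so the algebraic methods do not apply to it.

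Rigorous universality at the hard edge is known for invariant ensembles \cite{KV,DGKV} and for matrices with independent entries \cite{TV}. The closest result we know of is by Che and Lopatto \cite{CL}, who treat the least singular value of a sum of two independent Haar rotated matrices. In the bulk there are results for weakly interacting Hermitian matrices \cite{FG} and for polynomials in independent Wigner matrices \cite{GHW}. Chiral symmetry breaking itself was proved at infinite coupling for small unitary groups \cite{SS}. A Dirac operator is a sparse block matrix whose blocks are unitary and interact through the gauge action, and none of these theorems gives its microscopic spectrum.

Here, we prove the conjecture for staggered fermions on a fixed lattice in the limit of many colours. The proof covers all three symmetry classes, every value of the coupling and dynamical quarks. It does not require that the large $N$ limit of the gauge theory is known, or even unique. We are not aware of an earlier proof for an interacting gauge theory.

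Several ingredients have well known ancestors. The use of a small Gaussian component goes back to Refs.~\cite{Joh,ESY}, and conditioning on the distant eigenvalues to Ref.~\cite{BEY}. Our net argument is of the type common in the study of least singular values, see e.g. Ref.~\cite{RV}. The cube root estimate in Lemma~\ref{lflat} is a relative of Biane's regularity theorem for the free convolution \cite{Bia}.

Section~\ref{sec2} defines the model and sketches the argument. The theorems are stated in Sec.~\ref{sec3}. In Sec.~\ref{sec4}, we deduce the averages of ratios and show that the condensate is positive at strong coupling. Section~\ref{sec5} lists what remains open. The proofs of the theorems of Sec.~\ref{sec3} are given in Appendix~\ref{app}.

\section{Outline}\label{sec2}

Let $\K$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, with Dyson index $\beta=1,2,4$. The gauge group $\mathsf G_N\subset\K^{N\times N}$ is ${\rm SO}(N)$, ${\rm SU}(N)$ or ${\rm Sp}(N)$, respectively. The lattice is a fixed finite connected bipartite graph which is regular of degree $d\geq3$. Multiple edges are allowed. It has $V$ even sites $x$ and $V$ odd sites $y$, and we put $n=VN$. Each link $e=(x,y)$ carries a matrix $U_e\in\mathsf G_N$ and a fixed sign $t_e$. The Dirac operator is
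\begin{equation}\label{2.1}
 D=\begin{bmatrix}0&W\\-W^*&0\end{bmatrix},\qquad W_{xy}=\sum_{e=(x,y)}t_eU_e\,.
\end{equation}
The usual staggered operator on a hypercubic torus with even side lengths, in two or more dimensions, has this form up to a constant factor. The eigenvalues of $D$ are $\pm is_j$, where $s_1\leq\dots\leq s_n$ are the singular values of $W\in\K^{n\times n}$. For $\beta=4$ each Kramers pair is counted once, also in traces and determinants.

The links are distributed according to
\begin{equation}\label{2.2}
 d\Pb\propto \F(W)\,e^{NS(U)}\prod_e dU_e\,,\qquad S(U)=\sum_\gamma g_\gamma\re\tr U_\gamma\,.
\end{equation}
Here $dU_e$ is the Haar measure, $\gamma$ runs over a fixed finite set of loops, and $U_\gamma$ is the product of the links and inverse links along $\gamma$. The real numbers $g_\gamma$ are arbitrary and independent of $N$. For the Wilson action the loops are the plaquettes and $g_\gamma$ is proportional to the inverse 't~Hooft coupling. The quarks contribute
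\begin{equation}\label{2.3}
 \F(W)=\prod_f\prod_{j=1}^n(s_j^2+m_f^2)^{\alpha_f}\,,\qquad m_f=\frac{\mu_f}{2n}\,,
\end{equation}
with finitely many fixed $\mu_f>0$ and $\alpha_f\in\mathbb R$. Negative $\alpha_f$ are bosonic quarks, and $\F=1$ is the quenched theory. For any square matrix $X$ of size at most $n$ we write
\begin{equation}\label{2.4}
 h_X(\eta)=\frac1n\sum_j\frac{\eta}{s_j(X)^2+\eta^2}\,.
\end{equation}
Thus $h_W(\eta)=(2n)^{-1}\tr(D+\eta)^{-1}$ is the condensate at mass $\eta$.

The argument has three steps, which we now sketch. First, we resample a single link by a random rotation of size $\sqrt t$. On the modes with small singular values this rotation acts like a Ginibre matrix $Z$. The reason is a transversality property of the left and right singular vectors, which holds at every coupling because $d\geq3$. As a result, the small singular values of $W$ agree, up to errors of order $t^{3/2}$, with those of
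\begin{equation}\label{2.5}
 X=A+\sqrt t\,Z\,,
\end{equation}
where $A$ is independent of $Z$. We never need to compute $A$.

Second, $h_X$ varies little on scales $\eta\ll t$. Since $t^{3/2}\ll t$, every scale $\eta$ can be reached by a suitable $t$. The variations are summable over dyadic scales, so $h_W$ is almost constant between the macroscopic and the microscopic scale.

Third, the singular values of the matrix \eqref{2.5} have the density of a chiral ensemble times a group integral, which does not factorize. Its logarithm is however convex and symmetric. Hence the force which it exerts on the smallest singular values is bounded by the force on larger ones, and the latter is small by the second step. The smallest singular values therefore form a pure log-gas. A monotonicity argument shows that this gas sees the rest of the spectrum only through the condensate.

\section{Main result}\label{sec3}

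We define the condensate and the microscopic eigenvalues by
\begin{equation}\label{3.1}
 \Sigma_N=h_W(n^{-1/2})\,,\qquad \zeta_j=2n\,s_j\,.
\end{equation}
The first theorem shows that the choice of the mass $n^{-1/2}$ is immaterial. In particular, $\Sigma_N$ is the condensate of Banks and Casher, for which one takes $N\to\infty$ first and $\eta\to0$ afterwards.

\begin{theorem}\label{th1}
There is a constant $C$ with the following property. For every $\xi\in(0,1/2)$ and all large $N$, with probability at least $1-\exp(-n^{\xi/2})$, we have $\Sigma_N\leq C$ and
\begin{equation}\label{3.2}
 |h_W(\eta)-\Sigma_N|\leq C\big(\eta^{1/30}+(n\eta)^{-1/30}\big)\qquad\text{for all } n^{-1+\xi}\leq\eta\leq1\,.
\end{equation}
\end{theorem}

For $\sigma>0$, let $\E^{\rm RMT}_\sigma$ be the average over the chiral Gaussian ensemble with the same quarks and with condensate $\sigma$. This is the ensemble of all $W\in\K^{n\times n}$ with density proportional to
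\begin{equation}\label{3.3}
 \F(W)\exp\big(-\beta n\sigma^2\tr W^*W/2\big)\,.
\end{equation}

\begin{theorem}\label{th2}
Let $\phi$ be a continuous function on $[0,\infty]^k$, and put
\[
 \Phi_n(\sigma)=\E^{\rm RMT}_\sigma\phi(\zeta_1,\dots,\zeta_k)\,.
\]
For every continuous function $\Theta$ with compact support in $(0,\infty)$,
\begin{equation}\label{3.4}
 \lim_{N\to\infty}\E\Big[\Theta(\Sigma_N)\big(\phi(\zeta_1,\dots,\zeta_k)-\Phi_n(\Sigma_N)\big)\Big]=0\,.
\end{equation}
In particular, if $\Sigma_N\to\Sigma>0$ in probability along a sequence of $N$, then along this sequence
\begin{equation}\label{3.5}
 \E\,\phi(\zeta_1,\dots,\zeta_k)-\E^{\rm RMT}_\Sigma\phi(\zeta_1,\dots,\zeta_k)\to0\,.
\end{equation}
Moreover, without any assumption on $\Sigma_N$,
\begin{equation}\label{3.6}
 \E\sum_j\frac{y}{\zeta_j^2+y^2}\leq C\qquad\text{for all } y\geq1\,.
\end{equation}
\end{theorem}

The constants are uniform when $g_\gamma$, $\alpha_f$ and $\mu_f>0$ range over compact sets. Theorem~\ref{th1} and the bound \eqref{3.6} also hold for the ensemble \eqref{3.3}, uniformly for $\sigma$ in compact subsets of $(0,\infty)$.

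The function $\Theta$ restricts the statement to gauge fields which break chiral symmetry. The form \eqref{3.4} remains meaningful at a first order transition, where $\Sigma_N$ need not concentrate. It then says that every phase with a positive condensate has random matrix statistics on its own scale.

\section{Applications}\label{sec4}

We first treat ratios of characteristic polynomials, in Sec.~\ref{sec4.1}. In Sec.~\ref{sec4.2} we turn to strong coupling.

\subsection{Ratios of characteristic polynomials}\label{sec4.1}

For fixed complex $\kappa_{a1},\kappa_{a2}$ with $\re\kappa_{a1}\neq0$, consider
\begin{equation}\label{4.1}
 \mathcal R=\prod_{a=1}^k\frac{\det\big(W^*W+(\kappa_{a2}/2n)^2\big)}{\det\big(W^*W+(\kappa_{a1}/2n)^2\big)}=\prod_{a=1}^k\prod_{j=1}^n\frac{\zeta_j^2+\kappa_{a2}^2}{\zeta_j^2+\kappa_{a1}^2}\,.
\end{equation}
Unequal numbers of determinants in the numerator and denominator are accounted for by $\F$.

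\begin{corollary}\label{cor}
Equations \eqref{3.4} and \eqref{3.5} hold with $\mathcal R$ in place of $\phi$.
\end{corollary}

\begin{proof}
Every factor is $1+O((\zeta_j^2+1)^{-1})$. Hence there is a $y_0\geq1$ such that $|\mathcal R|^2\leq\mathcal R_{y_0}$, where
\[
 \mathcal R_y=\prod_j\big[(\zeta_j^2+y)/(\zeta_j^2+1)\big]^{2k}\,.
\]
The partial products over $j\leq l$ obey the same bound. The derivative $\partial_y\log\E\mathcal R_y$ is $2k$ times the mean of $\sum_j(\zeta_j^2+y)^{-1}$ in a theory with two additional quarks. By \eqref{3.6} for that theory it is bounded on $[1,y_0]$, so $\E\mathcal R_{y_0}\leq C$.

The bound \eqref{3.6} also gives $\E\#\{j:\zeta_j\leq y\}\leq Cy$ and $\E\sum_{\zeta_j>y}\zeta_j^{-2}\leq C/y$. Therefore the partial products converge to $\mathcal R$ as $l\to\infty$, in probability and then in $L^1$, uniformly in $N$. The same holds in the ensemble \eqref{3.3}. The partial products are continuous on $[0,\infty]^l$, and Theorem~\ref{th2} applies to them.
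\end{proof}

For $\beta=1,4$ and the physical exponents of table~\ref{t1}, the Gaussian averages are those which Ref.~\cite{KG} expresses through Pfaffians. Thus these Pfaffians give the large $N$ partition functions of the gauge theory, although its eigenvalue density does not factorize.

\begin{table}[ht]\centering
\begin{tabular}{c|c|l|c|l}
 gauge group & $\beta$ & limiting ensemble & $\alpha_f$ per staggered field & structure\\ \hline
 ${\rm SO}(N)$ & 1 & real chiral & 1 & Pfaffian\\
 ${\rm SU}(N)$ & 2 & complex chiral & 1 & determinant\\
 ${\rm Sp}(N)$ & 4 & quaternionic chiral & 2 & Pfaffian
\end{tabular}
\caption{\label{t1} The gauge theories covered by Theorem~\ref{th2}.}
\end{table}

\subsection{Strong coupling}\label{sec4.2}

\begin{theorem}\label{th3}
Let $\Sigma_0=\sqrt{d-1}/d$. For every $\epsilon>0$ there is a $g_*>0$ such that $\Pb(|\Sigma_N-\Sigma_0|>\epsilon)\to0$ whenever $\sum_\gamma|g_\gamma|\leq g_*$.
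\end{theorem}

The value $\Sigma_0$ is the familiar strong coupling condensate \cite{KMP}.

\begin{proof}
Consider first independent Haar links. They are asymptotically free \cite{CS}, so $\E N^{-1}\tr U_\gamma\to0$ unless the closed walk $\gamma$ reduces to a point by backtracking. The moments of $iD$ therefore converge to the numbers of closed walks on the $d$-regular tree. These are the moments of the Kesten--McKay law \cite{McK}, whose density at zero is $\Sigma_0/\pi$. Hence $\E h_W(\eta)\to h_0(\eta)$, with $h_0(0+)=\Sigma_0$.

Fix $\eta$ so small that $|h_0(\eta)-\Sigma_0|+C\eta^{1/30}\leq\epsilon/2$, where $C$ is the constant of Theorem~\ref{th1} for $\sum|g_\gamma|\leq1$. On a fixed product of the groups $\mathsf G_N$, a function with Lipschitz constant $L$ in the Hilbert--Schmidt metric deviates from its mean by $r$ with probability at most $2e^{-cNr^2/L^2}$ \cite{Led}. For $h_W(\eta)$ we have $L=O(N^{-1/2})$. So $|h_W(\eta)-h_0(\eta)|\leq\epsilon/3$ outside a set of Haar measure $e^{-c'N^2}$. The density of $\Pb$ is at most $\exp(2N^2\sum|g_\gamma|+CN\log N)$. If $g_*<\min(1,c'/2)$, this set is also negligible for $\Pb$, and Theorem~\ref{th1} completes the proof.
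\end{proof}

At strong coupling Theorem~\ref{th2} is thus unconditional. For example, combining it with Edelman's formulae \cite{Ede}, we find for the quenched theory
\begin{equation}\label{4.2}
 \lim_{N\to\infty}\Pb(2n\Sigma_Ns_1>\zeta)=\begin{cases}e^{-\zeta/2-\zeta^2/8}&\text{for }{\rm SO}(N)\,,\\ e^{-\zeta^2/4}&\text{for }{\rm SU}(N)\,.\end{cases}
\end{equation}

\section{Remarks and conclusions}\label{sec5}

We showed that a positive condensate forces chiral random matrix statistics in a large $N$ lattice gauge theory. The three symmetry classes were treated by one argument. Of the gauge action we used only that it changes little under perturbations of small rank or small norm. This is why the coupling can be arbitrary.

The result has definite limits. The lattice is fixed and the constants, including $g_*$, depend on it. We prove nothing about the infinite volume limit at $N=3$ or about the continuum limit. Outside the strong coupling region we do not decide whether the condensate is positive. The staggered operator only leads to the ensembles of topological index zero. Finally, a chemical potential should lead to the chiral ensembles with two matrices \cite{APS,KG}. That problem requires control of a second low energy constant and is not solved here.

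\appendix
\section{Details of the calculations}\label{app}

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Constants $c,C$ do not depend on $N$, which is always large. A \emph{Ginibre matrix} has independent centred isotropic Gaussian entries in $\K$ with $\E|Z_{ij}|^2=1/n$. We put
\[
 \alpha=\sum_f\alpha_f\,,\qquad \ell_\eta=\sum_j\log(s_j^2+\eta^2)\,.
\]
We use the following standard facts \cite{Led}. Let $Q$ be a probability measure on a Euclidean space with density $e^{-\mathcal V}$ and ${\rm Hess}\,\mathcal V\geq cn$. Then ${\rm Var}\,F\leq Cn^{-1}\E\|\nabla F\|^2$, and $\E\exp(c'n\,{\rm dist}(\cdot,\Omega)^2)\leq C$ for every set with $Q(\Omega)\geq1/3$. Also, the Gaussian matrices below have norm at most $\Lambda\geq C$ outside an event of probability $e^{-cn\Lambda^2}$.

\subsection{Transversality}\label{app1}

Fix a link $e_0=(x_0,y_0)$. We may assume $t_{e_0}=1$, since $W$ and $-W$ have the same singular values. Let $\Pi$ be a fixed orthogonal projection in $\K^N$ of rank $\lceil N/4\rceil$. Vectors $u,v\in\K^n$ have components $u_x,v_y\in\K^N$.

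\begin{lemma}\label{ltrans}
There is a $\delta>0$ such that, with probability at least $1-e^{-N}$, for all $u,v$ and all sites $x,y$,
\begin{gather}
 \|Wv\|+\|\Pi v_y\|\geq\delta\|v\|\,,\qquad \|W^*u\|+\|\Pi u_x\|\geq\delta\|u\|\,,\label{a1}\\
 \|Wv\|+\|W^*u\|+\|u_{x_0}-U_{e_0}v_{y_0}\|\geq\delta(\|u\|+\|v\|)\,.\label{a2}
\end{gather}
\end{lemma}

\begin{proof}
For fixed $u,v$, the joint law of the vectors $U_ev_y$ and $U_e^*u_x$ is at most $e^{CN}$ times their law for independent Haar links. Indeed, in suitable bases these vectors are given by the first column and row of $U_e$. A Haar matrix can be written as $R(1_2\oplus U')R'$, where $U'$ is Haar distributed on $\mathsf G_{N-2}$ and independent of $(R,R')$. The factors $R,R'$ determine the first row and column and differ from $1$ by matrices of bounded rank. Replacing them by $1$ changes $NS$ by $O(N)$ and, by interlacing, $\log\F$ by $O(\log N)$. So we may compute with Haar links. We use that a uniform point on a sphere of radius $r$ in $\mathbb R^m$ lies in a given ball of radius $\epsilon$ with probability at most $(C\epsilon/r)^{m-1}$.

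For \eqref{a1} it suffices, by symmetry, to exclude unit vectors with $\Pi v_{y_1}=0$ and $\|Wv\|\leq\epsilon$, for a given site $y_1$ and a small $\epsilon$. Round $\max(\|v_y\|,\epsilon)$ up to a number $r_y\in\epsilon2^{\mathbb N_0}$. The number of choices of $(r_y)$ does not depend on $N$. For each choice, the vectors $v$ have a $C\epsilon$-net of size $\prod_y(Cr_y/\epsilon)^{\beta N_y}$, where $N_{y_1}=N-\lceil N/4\rceil$ and $N_y=N$ otherwise. For a vector in the net, the components $(Wv)_x$ are independent. Using at each $x$ the link to the neighbour with the largest $r_y$, we get
\[
 \Pb_{\rm Haar}(\|Wv\|\leq C\epsilon)\leq\prod_x\Big(C\epsilon/\max_{y\sim x}r_y\Big)^{\beta N-1}.
\]
Let $S_\rho=\{y:r_y>\rho\}$, and let $\partial S_\rho$ be the set of its neighbours. The logarithm of the union bound is at most
\[
 CN+\int_\epsilon^{\max r_y}\Big[\beta\sum_{y\in S_\rho}N_y-(\beta N-1)|\partial S_\rho|\Big]\frac{d\rho}\rho\,.
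\]
The graph is regular and connected. Hence $|\partial S_\rho|>|S_\rho|$ unless $S_\rho$ contains all odd sites, and then it contains $y_1$. In both cases the bracket is at most $V-\beta N/4$. As $\max r_y\geq V^{-1/2}$, a small $\epsilon$ makes the union bound smaller than $e^{-2N}$.

Now suppose that \eqref{a1} holds, that $\|u\|+\|v\|=1$, and that the left side of \eqref{a2} is at most a much smaller $\epsilon$. Apply \eqref{a1} to the longer of the two vectors, pass through the link $e_0$, and apply it to the other one. This shows that all $\|u_x\|$ and $\|v_y\|$ are at least $c$, with $c$ independent of $\epsilon$. Such pairs have a net of size $(C/\epsilon)^{2\beta VN}$. Fix a pair in the net.

By K\"onig's theorem the links split into $d\geq3$ perfect matchings. Choose two of them, $M_1$ and $M_2$, which avoid $e_0$. Condition on $U_e$ for $e\notin M_2$ and on $U_ev_y$ for $e\in M_2$. For $e\in M_2$, let $\vartheta_e$ be the sine of the angle between $U_ev_y$ and the line $u_x\K$. The component of $U_e^*u_x$ orthogonal to $v_y\K$ is then uniform on a sphere of radius $\vartheta_e\|u_x\|$ in dimension $m=\beta(N-1)$. So $\|W^*u\|\leq C\epsilon$ has conditional probability at most $\prod_{e\in M_2}(C\epsilon/\vartheta_e)^{m-1}$.

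Next, integration over the links in $M_1$ gives a factor $(C\epsilon)^{(\beta N-1)V}$ for the condition $\|Wv\|\leq C\epsilon$. Integration over $U_{e_0}$ gives $(C\epsilon)^{\beta N-1}$ for the third condition. Finally, $\vartheta_e$ has density proportional to $\vartheta^{m-1}(1-\vartheta^2)^{\beta/2-1}$, so $\E\vartheta_e^{1-m}\leq N^C$. The union bound is $e^{CN}\epsilon^{\beta N-C}$, which proves \eqref{a2}.
\end{proof}

\subsection{The Gaussian component}\label{app2}

Let $\tau>0$ be small. Let $H$ be independent of $U$, with density proportional to $e^{-n\|H\|_2^2/2}$ on the Lie algebra $\mathfrak g$ of $\mathsf G_N$. Define the configuration $U^0$ by replacing $U_{e_0}$ with $U_{e_0}^0=e^{-\sqrt\tau H}U_{e_0}$. Call $U^0$ \emph{regular} if it satisfies \eqref{a1} and \eqref{a2} with $\delta/2$. Since $\|U_{e_0}-U^0_{e_0}\|\leq\sqrt\tau\|H\|$, it is regular with probability at least $1-e^{-cN}$.

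By the invariance of the Haar measure, the conditional law of $H$ given $U^0$ is proportional to $\F\,dQ$, where
\begin{equation}\label{a3}
 dQ\propto\exp\big(-n\|H\|_2^2/2+n\T(H)\big)\,dH\,,\qquad n\T(H)=NS(U)\,.
\end{equation}
Here $U$ is regarded as a function of $H$. The derivative of $e^X$ in the direction $X'$ is $\int_0^1e^{sX}X'e^{(1-s)X}ds$, and the exponentials are unitary. Hence
\begin{equation}\label{a4}
 \|\nabla\T\|\leq C\sqrt\tau\,,\qquad \|\nabla\T(H)-\nabla\T(H')\|\leq\mathsf L\tau\|H-H'\|
\end{equation}
with a constant $\mathsf L\geq1$. The second bound also holds for $\|\cdot\|_2$, so $Q$ has Hessian at least $n/2$.

We will also add $\alpha\ell_{\eta_1}$ to $n\T$, for some $\eta_1\geq1/n$. The gradient of $\ell_{\eta_1}$ in $W$ is twice a block of the resolvent of $iD$ at $i\eta_1$. So \eqref{a4} then holds with $\mathsf L=C(1+1/(n\eta_1^2))$.

\begin{proposition}\label{pgauss}
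There are constants $c_0,c_1,C_1>0$, with $c_1\leq1$ and $C_1c_0\leq1/4$, for which the following holds. Let $U^0$ be regular, let $\T$ satisfy \eqref{a4}, and let $\Lambda\geq C$. Suppose that
\[
 \epsilon_1=\Lambda\sqrt\tau\,,\qquad\epsilon_2=\mathsf L\Lambda^3\tau^{3/2}
\]
are small. Then $H\sim Q$ can be coupled to a random matrix $A$ and an independent Ginibre matrix $Z$, both of size $p=p(U^0)\leq n$, such that $X=A+\sqrt tZ$ with $t=c_1^2\tau$ satisfies
\begin{equation}\label{a5}
 |\tilde s_j(W)-\tilde s_j(X)|\leq C_1\big(\epsilon_1+\tilde s_j(X)\big)\tilde s_j(X)+C_1\epsilon_2\qquad(1\leq j\leq n)
\end{equation}
with probability at least $1-e^{-cn\Lambda^2}$. Here $\tilde s_j=\min(s_j,c_0)$, and $s_j(X)=\infty$ for $j>p$.
\end{proposition}

\begin{proof}
\emph{Step 1.} The diffusion $dH_s=(\nabla\T(H_s)-H_s)\,ds+\sqrt{2/n}\,dB_s$ has the invariant law $Q$. Take a stationary solution. Let $G_s$ be the stationary solution without $\nabla\T$, driven by the same noise. Then
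\[
 H_0=G_0+\int_{-\infty}^0e^s\nabla\T(H_s)\,ds\,,\qquad\|H_s-G_s\|\leq C\sqrt\tau\,.
\]
We put $H=H_0$ and $G=G_0$, which has density proportional to $e^{-n\|G\|_2^2/2}$. By Jensen's inequality, $\int e^s\|G_s\|ds$ has the same Gaussian tail as $\|G\|$. On the event that both are at most $C\Lambda$, \eqref{a4} gives
\begin{equation}\label{a6}
 e^{\sqrt\tau H}=1+\sqrt\tau\,G+\sqrt\tau\,\nabla\T(0)+\tfrac\tau2G^2+O(\epsilon_2)\,.
\end{equation}
All error terms in this proof are in operator norm.

\emph{Step 2.} In its singular bases, write $W(U^0)=\diag(S_1,S_2)$. The block $S_1$ contains the $p$ singular values which are at most $\delta/4$. By \eqref{a1}, $p\leq\lceil N/4\rceil$. Let $L$ be the $N\times p$ matrix of the $x_0$-components of the corresponding left singular vectors. Let $R$ be $U_{e_0}^0$ times the matrix of the $y_0$-components of the right ones. By \eqref{a2},
\[
 \|La-Rb\|\geq\tfrac\delta4(\|a\|+\|b\|)\qquad\text{for all }a,b\in\K^p\,.
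\]
Hence there are $N\times p$ matrices $L^\vee,R^\vee$ of bounded norm with
\[
 L^*L^\vee=R^*R^\vee=1\,,\qquad L^*R^\vee=R^*L^\vee=0\,.
\]

We have $W-W(U^0)=O(\epsilon_1)$. Block elimination shows that $W$ is $\diag(W_1,S_2+O(\epsilon_1))$, multiplied on both sides by matrices $1+O(\epsilon_1)$. By \eqref{a6}, the Schur complement is
\begin{equation}\label{a7}
 W_1=A_0+\sqrt\tau\,L^*GR+\tau\,L^*G\mathcal KGR+O(\epsilon_2)\,,
\end{equation}
where $A_0$ and $\mathcal K$ depend only on $U^0$ and have bounded norm.

\emph{Step 3.} For a Ginibre matrix $Z$ of size $p$, put
\[
 \widetilde G=c_1\big(L^\vee ZR^{\vee*}-R^\vee Z^*L^{\vee*}\big)\,.
\]
For ${\rm SU}(N)$ we make $\widetilde G$ traceless by subtracting a multiple of the projection onto the orthogonal complement of the ranges of $L$ and $R$. This projection has rank $N-2p\geq N/3$. In all cases $\widetilde G\in\mathfrak g$, $\|\widetilde G\|_2\leq Cc_1\|Z\|_2$, and
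\[
 L^*\widetilde G=c_1ZR^{\vee*}\,,\qquad\widetilde GR=c_1L^\vee Z\,.
\]
For small $c_1$ the covariance of $\widetilde G$ is dominated by that of $G$. On an enlarged probability space we can thus write $G=G'+\widetilde G$, with $G'$ Gaussian and independent of $Z$. We restrict to the event $\|G'\|,\|Z\|\leq C\Lambda$. With $Y=\sqrt tZ$, Eq.~\eqref{a7} becomes
\begin{align*}
 W_1&=A_1+Y+E_1Y+YE_2+YTY+O(\epsilon_2)\\
 &=(1+E_1)\big[A_2+(1-YT)^{-1}Y\big](1+E_2)+O(\epsilon_2)\,.
\end{align*}
The matrices $A_1,A_2,E_1,E_2$ and $T=R^{\vee*}\mathcal KL^\vee$ depend only on $U^0$ and $G'$. We have $E_i=O(\epsilon_1)$ and $T=O(1)$.

\emph{Step 4.} After an arbitrarily small change of $T$, the matrix $1-TA_2$ is invertible. Put $A=A_2(1-TA_2)^{-1}$, or $A=0$ if $\|G'\|>C\Lambda$. No bound on $A$ is needed. The square bracket above equals
\[
 W_2=(1-YT)^{-1}X(1-TA_2)\,.
\]
Since $(1-TA_2)^{-1}=1+TA=1-TY+TX$,
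\[
 W_2^{-1}=(1-TY)X^{-1}(1-YT)+T(1-YT)\,.
\]
So $1/s_j(W_2)=(1+O(\epsilon_1))/s_j(X)+O(1)$. The singular values of $S_2+O(\epsilon_1)$ exceed $\delta/8$. For small $c_0$ we obtain \eqref{a5}.
\end{proof}

We record two consequences of \eqref{a5}. For $\epsilon_2\leq\eta\leq1$,
\begin{equation}\label{a8}
\begin{gathered}
 c\leq\frac{1+h_W(\eta)}{1+h_X(\eta)}\leq C\,,\\
 |h_W(\eta)-h_X(\eta)|\leq C\Big(\epsilon_1+\eta^{1/3}+\frac{\epsilon_2}\eta\Big)\big(1+h_X(\eta)\big)\,.
\end{gathered}
\end{equation}
For the second bound, compare the terms with $s_j\leq\eta^{1/3}$ one by one. The others contribute $O(\eta^{1/3})$.

\subsection{Two estimates at a fixed scale}\label{app3}

In this subsection $n^{-1+\xi}\leq\eta\leq1$ and $K=n\eta$.

\begin{lemma}\label{lconc}
Let $Q$ have density $e^{-\mathcal V}$ with ${\rm Hess}\,\mathcal V\geq cn$. Let $H\mapsto W(H)$ be a map into square matrices of size at most $n$ which is $C\sqrt\tau$-Lipschitz for $\|\cdot\|_2$, where $\tau/\eta\leq K^{1/10}$. Let $\hat h(\eta')$ be the $Q$-median of $h_W(\eta')$. Then, under $Q$ and under the probability measure proportional to $\F\,dQ$,
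\[
 |h_W(\eta')-\hat h(\eta')|\leq K^{-1/3}\big(1+\hat h(\eta')\big)\qquad\text{for all }\eta'\in[\eta,1]\,,
\]
outside an event of probability $e^{-K}$.
\end{lemma}

\begin{proof}
Consider first $\eta'=\eta$. Write $\theta=\tau/\eta$ and $h=h_W(\eta)$. Differentiation in the singular values gives
\begin{equation}\label{a9}
 \|\nabla\sqrt h\|_2\leq C\sqrt{n\theta}/K\,,\qquad\|\nabla\ell_\eta\|_2\leq C\sqrt{n\theta h}\,.
\end{equation}
Moreover, $\partial_\eta\ell_\eta=2nh_W(\eta)$ and $\eta h_W(\eta)$ is increasing. Hence
\[
 |\log\F-\alpha\ell_\eta|\leq CKh\log n\,.
\]

Let $\lambda$ be the median of $\alpha\ell_\eta$. Let $\Omega_\pm$ be the set on which $|h^{1/2}-\hat h^{1/2}|\leq C\sqrt\theta/K$ and $\pm(\alpha\ell_\eta-\lambda)\geq0$. For large $C$ both sets have $Q$-measure at least $1/3$. The set $\Omega_+$ shows that
\[
 \E_Q\F\geq e^\lambda n^{-CK(1+\hat h)}\,.
\]
Put $r=\sqrt n\,{\rm dist}(H,\Omega_-)$, so that $\E_Qe^{cr^2}\leq C$. Integrating \eqref{a9} along the segment to the nearest point of $\Omega_-$, we get $|h^{1/2}-\hat h^{1/2}|\leq C(1+r)\sqrt\theta/K$ and
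\begin{align*}
 \log\F&\leq\lambda+Cr(\theta\hat h)^{1/2}+Cr^2\frac{\theta\log n}K+CK(1+\hat h)\log n\\
 &\leq\lambda+\frac c2r^2+C'K(1+\hat h)\log n\,.
\end{align*}
So the mean of $e^{cr^2/2}$ in the tilted measure is at most $n^{CK(1+\hat h)}$. Therefore $r^2\leq CK(1+\hat h)\log n$ outside probability $n^{-K}$, and then
\[
 |h-\hat h|\leq C(\theta\log n/K)^{1/2}(1+\hat h)\,.
\]
The case of $Q$ itself is $\F=1$. The bounds only improve for $\eta'>\eta$. Since $h_W$ and $\hat h$ are $n^2$-Lipschitz in $\eta'$, a union bound over a grid finishes the proof.
\end{proof}

\begin{lemma}\label{lflat}
Let $X=A+\sqrt tZ$ with any fixed matrix $A$ of size $p\leq n$, and let $\theta=t/\eta\in[1,K^{1/10}]$. Put $\bar h=\E h_X$ and $M=1+\sup_{\eta'\geq\eta}\bar h(\eta')$. Then
\[
 {\rm Var}\,h_X(\eta')\leq C\theta\bar h(\eta')/K^2\qquad\text{for }\eta'\geq\eta\,.
\]
If $M\leq\log^2n$, then also
\[
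 |\bar h(\eta')-\bar h(\eta)|\leq CM\theta^{-1/3}\qquad\text{for }\eta\leq\eta'\leq2\eta\,.
\]
\end{lemma}

\begin{proof}
The variance bound follows from \eqref{a9}. Let $\mathcal G_X(\eta')$ be the resolvent of $\left[\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right]$ at $i\eta'$, where quaternions are written as complex $2\times2$ blocks. Both diagonal blocks have trace $inh_X$. Put $\omega(\eta')=\eta'+t\bar h(\eta')$. Gaussian integration by parts gives
\[
 \E\,\mathcal G_X(\eta')=\mathcal G_A(\omega)\Big(1+it\,\E\big[(h_X-\bar h)\mathcal G_X\big]+\frac tn\,\E\big[\mathcal G_X^\sharp\mathcal G_X\big]\Big)\,.
\]
Here $\mathcal G_X^\sharp$ vanishes for $\beta=2$. For $\beta=1,4$ it consists of the transposed or dual off-diagonal blocks, so $\|\mathcal G_X^\sharp\|_2\leq C\|\mathcal G_X\|_2$. We take the trace and use
\[
 \|\mathcal G_X\|_2^2\leq Cnh_X/\eta'\,,\qquad\|\mathcal G_A\|_2^2\leq Cnh_A(\omega)/\omega\,,\qquad\|\mathcal G_A\|\leq1/\eta'\,,
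\]
together with $\omega\geq t\bar h$ and the variance bound. The two error terms are at most $C(\theta/K)(h_A(\omega)\bar h)^{1/2}$ and $C(\theta/K)\bar h$. Thus
\begin{equation}\label{a10}
 h_A(\omega(\eta'))=\bar h(\eta')\big(1+O(\theta/K)\big)\qquad\text{for all }\eta'\geq\eta\,.
\end{equation}

Let $\psi(\omega)=\omega-th_A(\omega)$, and let $\omega_1\leq\omega_2$ be the two numbers $\omega(\eta)$ and $\omega(\eta')$, where now $\eta'\leq2\eta$. Since $\theta^2M/K\to0$, Eq.~\eqref{a10} gives $0<\psi(\omega_i)\leq3\eta$. As $\psi(\omega)/\omega$ is increasing, $\psi>0$ on $[\omega_1,\infty)$. The continuous function $\omega(\cdot)$ takes every value in this interval, so $h_A\leq2M$ there.

Let $a_j$ be the singular values of $A$. For $\omega\geq\omega_1$, put $\rho=8M/h_A(\omega)\geq4$. The terms with $a_j>\rho\omega$ contribute at most $(2/\rho)h_A(\rho\omega)\leq h_A(\omega)/2$ to $h_A(\omega)$. Keeping only the other terms, we find
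\[
 \psi'(\omega)=\frac{\psi(\omega)}\omega+\frac{2t}n\sum_j\frac{\omega^2}{(a_j^2+\omega^2)^2}\geq\frac{\psi(\omega)}\omega+\frac{th_A(\omega)}{(\rho^2+1)\omega}\geq\frac1{\rho^2+1}\,.
\]
Hence $t|h_A'|=|1-\psi'|\leq(\rho^2+1)\psi'$, and therefore $|(h_A^3)'|\leq CM^2\psi'/t$. Integration gives
\[
 |h_A(\omega_2)^3-h_A(\omega_1)^3|\leq CM^2/\theta\,.
\]
With \eqref{a10} the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}\label{app4}

Let $n^{-1+\xi}\leq\eta\leq\eta_0$, where $\eta_0$ is a small constant. Put
\[
 \theta=\min(n\eta,1/\eta)^{1/10}\,,\qquad\tau=\theta\eta\,.
\]
Condition on a regular $U^0$, and let $\hat h$ be the median for the measure \eqref{a3}. Apply Proposition~\ref{pgauss} with a large constant $\Lambda$. Then $\epsilon_1+\eta^{1/3}+\epsilon_2/\eta\leq C\theta^{-1/3}$.

With positive probability three things happen together: \eqref{a5} holds, the conclusion of Lemma~\ref{lconc} holds for $W$ under $Q$, and it holds for $X$ given $A$. By the variance bound, the medians of $h_X$ may be replaced by the means $\bar h$. At such a sample point \eqref{a8} compares $\hat h$ with $\bar h$, so Lemma~\ref{lflat} carries over to the deterministic function $\hat h$. Now apply Lemma~\ref{lconc} to the true conditional law $\F\,dQ$. With $M(\eta)=1+\sup_{\eta'\geq\eta}h_W(\eta')$, we obtain the following. Outside an event of $\Pb$-probability $e^{-cN}+e^{-n^\xi}$, if $M(\eta)\leq\log n$, then
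\begin{equation}\label{a11}
 \sup_{\eta\leq\eta'\leq2\eta}|h_W(\eta')-h_W(\eta)|\leq CM(\eta)\big(\eta^{1/30}+(n\eta)^{-1/30}\big)\,.
\end{equation}

We take a union bound over a dyadic sequence of $\eta$ which ends at $n^{-1+\xi}$. Always $M(\eta)\leq2M(2\eta)$, and $M$ is bounded at scales of order $\eta_0$. The last factor in \eqref{a11} has a bounded sum over the dyadic scales. Induction from large to small scales thus gives $M\leq C$ throughout. Summing \eqref{a11} between $\eta$ and $n^{-1/2}$ yields \eqref{3.2}.

For the ensemble \eqref{3.3}, condition instead on $W-\sqrt\tau H$ with an independent Ginibre matrix $H$. Then $Q$ is Gaussian, and under $Q$ we have exactly $W=A+\sqrt tZ$ with $c\tau\leq t\leq\tau$. The same proof applies. In this ensemble $\Sigma_N\to\sigma$ in probability. This follows from the quarter circle law, Lemma~\ref{lconc} with $\tau=1$ and fixed $\eta$, and \eqref{3.2}.\qed

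\subsection{Proof of Theorem \ref{th2}}\label{app5}

We fix
\[
 \xi=1/2000\,,\quad J=\lfloor n^\xi\rfloor\,,\quad\tau=n^{-0.9}\,,\quad\eta_1=n^{-0.6}\,,\quad\Lambda=\log n\,,\quad r_0=n^{-0.95}\,,
\]
and use Theorem~\ref{th1} with the exponent $\xi/2$. An event is \emph{negligible} if its probability is at most $\exp(-n^c)$. Outside a negligible event, $\#\{j:s_j\leq E\}\leq2nEh_W(E)\leq CnE$ for $E\geq n^{-1+\xi/2}$, and
\begin{equation}\label{a12}
 \frac\pi{2nE}\,\#\{j:s_j\leq E\}=\Sigma_N+o(1)\qquad\text{uniformly for }n^{-1+2\xi/3}\leq E\leq n^{-0.6}\,.
\end{equation}
To see this, take any sequence of configurations satisfying \eqref{3.2} with $\Sigma_N\to\sigma$, and any such $E$. The measures $\nu=(nE)^{-1}\sum_j\delta_{s_j/E}$ satisfy $\int y(s^2+y^2)^{-1}d\nu=h_W(Ey)\to\sigma$ for each $y>0$. By the continuity theorem for Stieltjes transforms they converge vaguely to $(2\sigma/\pi)\,ds$.

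\medskip
\emph{Step 1. Passing from $W$ to $X$.} Write $\log\F=\alpha\ell_{\eta_1}+\Psi$, where
\[
 \Psi=\sum_jq(s_j)\,,\qquad q(s)=\sum_f\alpha_f\log\frac{s^2+m_f^2}{s^2+\eta_1^2}\,,\qquad|q'(s)|\leq\frac{C\eta_1^2}{(s+1/n)(s^2+\eta_1^2)}\,.
\]
Let $\Pb_1$ be the measure with $e^{\alpha\ell_{\eta_1}}$ in place of $\F$. Under $\Pb_1$ we apply Proposition~\ref{pgauss}, with $\mathsf L=Cn^{0.2}$. Then $\epsilon_1\leq n^{-0.44}$ and $\epsilon_2\leq n^{-1.14}$. On the enlarged space, $\Pb$ is proportional to $e^{\Psi(W)}\Pb_1$. We have $|\Psi|\leq Cn\log n$, while \eqref{a5} fails with probability $e^{-cn\log^2n}$ for regular $U^0$. So this failure stays negligible after weighting by $e^{\Psi(W)}$ or $e^{\Psi(X)}$.

Let $\mathcal D$ be the set of $\eta\in[n^{-1+\xi},1]$ which are powers of two. By Theorem~\ref{th1} and \eqref{a8}, there is a $C_0$ such that $h_X\leq C_0$ on $\mathcal D$ outside a $\Pb$-negligible event. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,C_0+1]$ and to $0$ on $[C_0+2,\infty)$. Define
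\[
 \chi=\prod_{\eta\in\mathcal D}\chi_0(h_X(\eta))\,,\qquad d\widetilde\Pb\propto1_{\{U^0\text{ regular}\}}\,\chi\,e^{\Psi(X)}\,d\Pb_1\,.
\]
On the support of $\chi$ we have $\#\{j:s_j(X)\leq E\}\leq CnE$ for $E\geq n^{-1+\xi}$. There, \eqref{a5} and the bound on $q'$ give
\[
 |\Psi(W)-\Psi(X)|\leq C\big(\epsilon_1n\eta_1+n\eta_1^2\log n+\epsilon_2n^{1+\xi}\big)\leq n^{-0.03}\,.
\]
Hence $d\widetilde\Pb/d\Pb=1+o(1)$ outside an event which is negligible for both measures. The part of the support of $\chi$ on which $\nabla\chi\neq0$ has negligible mass for $e^{\Psi(X)}\Pb_1$, relative to the normalization of $\widetilde\Pb$.

By \eqref{a5}, the first $k$ microscopic singular values of $W$ and $X$ are asymptotically equal, and the counting estimates above also hold for $X$. From now on $s_j$, $\zeta_j$ and $h$ refer to $X$.

Under $\widetilde\Pb$, given $U^0$ and $A$, the singular values have density proportional to
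\begin{equation}\label{a13}
 \chi(s)\,e^{B(s)}\prod_{i<j}|s_j^2-s_i^2|^\beta\prod_js_j^{\beta-1}\exp\Big(q(s_j)-\frac{\beta n}{2t}s_j^2\Big)\,,
\end{equation}
where
\[
 B(s)=\log\iint\exp\Big(\frac{\beta n}t\re\tr A^*O\diag(s)O'\Big)\,dO\,dO'\,.
\]
The integrals run over the full unitary group of $\K^p$. The function $B$ is convex on $\mathbb R^p$ and invariant under permutations and sign changes. Consequently
\begin{equation}\label{a14}
 0\leq\partial_1B\leq\partial_2B\leq\dots\leq\partial_pB\qquad\text{if }0\leq s_1\leq\dots\leq s_p\,.
\end{equation}

\medskip
\emph{Step 2. The force is small.} For $1/2n\leq r<r'\leq1$, put
\[
 f(s)=\frac s{s^2+r^2}-\frac s{s^2+r'^2}\geq0\,.
\]
We integrate by parts in \eqref{a13} along the vector field $\sum_jf(s_j)\partial_j$. There are no boundary terms, since $f(0)=0$. The interaction contributes
\[
 2\beta\sum_{i<j}\frac{s_if(s_i)-s_jf(s_j)}{s_i^2-s_j^2}=\beta n^2\big(h(r)^2-h(r')^2\big)+O\big(nh(r)/r\big)\,.
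\]
The sums of $f'$, $f/s$ and $fq'$ are $O(nh(r)/r)$, because $|sq'(s)|\leq C$. Also $\sum_js_jf(s_j)\leq nr'h(r')$. The term with $\nabla\chi$ is $O(n^{-10})$ by Step 1. Thus
\begin{equation}\label{a15}
 \widetilde\E\big[h(r)^2-h(r')^2\big]+\frac1{\beta n^2}\widetilde\E\sum_jf(s_j)\partial_jB=O\Big(\frac{\widetilde\E h(r)}{nr}+\frac{r'}t\widetilde\E h(r')+n^{-10}\Big)\,.
\end{equation}

First take $r'=r_0$. Then $h(r')\leq C$ and $r'/t\to0$. Dropping the nonnegative term with $B$, we get $\widetilde\E h(r)^2\leq C+C\widetilde\E h(r)$, so $\widetilde\E h(r)\leq C$. Since $h_W(r)\leq2n$, negligible events do not matter, and \eqref{a8} transfers this bound to $W$ under $\Pb$. For $r\geq r_0$ it follows from Theorem~\ref{th1}. This proves \eqref{3.6}.

Next take $r=r_0$ and $r'=2r_0$. By \eqref{3.2} and \eqref{a8}, $|h(r)-h(r')|\leq Cn^{-1/600}$ outside a negligible event. So
\begin{equation}\label{a16}
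 \widetilde\E\sum_jf(s_j)\partial_jB\leq Cn^{2-1/600}\,.
\end{equation}

We call $s_1,\dots,s_J$ \emph{inner} and the others \emph{outer}. Put $\sigma_X=\pi(J+1)/\zeta_{J+1}$. By \eqref{a12}, $\sigma_X-\Sigma_N\to0$ in probability. Fix $\sigma>0$ and $0<\epsilon<\sigma/10$. Let $\mathcal E$ be the event that
\begin{itemize}
\item[(i)] $|\pi j/\zeta_j-\sigma|\leq2\epsilon$ for $J<j\leq J^4$, and $\zeta_j\geq cj$ for all $j>J$;
\item[(ii)] at least $cnr_0$ outer values lie in $[r_0,2r_0]$;
\item[(iii)] the outer values contribute at most $C_0$ to $h(\eta)$ for each $\eta\in\mathcal D$.
\end{itemize}
This event depends only on the outer values. By the counting estimates, the probability that $|\sigma_X-\sigma|\leq\epsilon$ while $\mathcal E$ fails tends to zero.

On $[r_0,2r_0]$ we have $f\geq c/r_0$. So on $\mathcal E$, by \eqref{a14}, $\sum_jf(s_j)\partial_jB\geq cn\,\partial_JB$. Let
\[
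 \Delta=B(s)-B(0,\dots,0,s_{J+1},\dots,s_p)\,.
\]
By convexity and \eqref{a14}, $0\leq\Delta\leq\sum_{i\leq J}s_i\partial_iB\leq CJ^2n^{-1}\partial_JB$ on $\mathcal E$. Hence \eqref{a16} gives
\begin{equation}\label{a17}
 \widetilde\E[1_{\mathcal E}\Delta]\leq CJ^2n^{-1/600}\to0\,.
\end{equation}

\medskip
\emph{Step 3. The law of the inner values.} For an increasing sequence $y=(y_j)_{J<j\leq J^4}$, let $\pi_y$ be the probability measure on $0<\zeta_1<\dots<\zeta_J<y_{J+1}$ with density proportional to
\begin{equation}\label{a18}
 \prod_{i<j\leq J}(\zeta_j^2-\zeta_i^2)^\beta\prod_{i\leq J}\Big[\zeta_i^{\beta-1}\prod_f(\zeta_i^2+\mu_f^2)^{\alpha_f}\prod_{J<j\leq J^4}(y_j^2-\zeta_i^2)^\beta\Big]\,.
\end{equation}
Condition on $U^0$, $A$ and outer values in $\mathcal E$, and take $y_j=\zeta_j$. The inner values add at most $J/(n\eta)\leq1$ to $h(\eta)$ for $\eta\in\mathcal D$. By (iii), $\chi=1$ for all of their positions.

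Apart from $e^\Delta$, the density \eqref{a13} differs from \eqref{a18} by the Gaussian factor, the factors with $\eta_1$ and the interaction with $j>J^4$. By (i), the logarithms of these three vary by at most
\[
 C\big(J^3/(nt)+J^3/(n\eta_1)^2+1/J\big)\to0\,.
\]
So, if $P$ denotes the conditional law, $\pi_y$ is proportional to $e^{-\Delta+o(1)}P$. By \eqref{a17}, the total variation distance between $P$ and $\pi_y$ tends to zero in probability on $\mathcal E$.

\medskip
\emph{Step 4. Comparison.} We use the Holley--Preston criterion \cite{KR}. If two probability densities on $\mathbb R^J$ satisfy
\[
 p(\zeta\wedge\zeta')\,p'(\zeta\vee\zeta')\geq p(\zeta)\,p'(\zeta')\,,
\]
then every bounded increasing function has a mean under $p'$ at least as large as under $p$. The kernel $(b^2-a^2)_+^\beta$ is totally positive of order two on $(0,\infty)^2$. So \eqref{a18} is log-supermodular in $(\zeta,y)$, and the criterion shows that $\pi_y$ is stochastically increasing in $y$.

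Write $\pi^\sigma$ for $\pi_y$ with $y_j=\pi j/\sigma$, and let $\phi$ be continuous and increasing. By (i) and Step 3, on $\{|\sigma_X-\sigma|\leq\epsilon\}$,
\begin{equation}\label{a19}
 \pi^{\sigma+2\epsilon}(\phi)-o(1)\leq\widetilde\E[\phi\mid U^0,A,\text{outer values}]\leq\pi^{\sigma-2\epsilon}(\phi)+o(1)\,,
\end{equation}
where $o(1)$ tends to zero in probability.

Steps 2 and 3 also apply to the ensemble \eqref{3.3}. Its singular values have the density \eqref{a13} with $\chi=1$, $B=0$, $t=\sigma^{-2}$ and $q(s)=\sum_f\alpha_f\log(s^2+m_f^2)$. So \eqref{3.6} and \eqref{a19} hold there as well. Applying \eqref{a19} to the Gaussian ensembles with condensates $\sigma\pm4\epsilon$, we get
\[
 \Phi_n(\sigma+4\epsilon)\leq\pi^{\sigma+2\epsilon}(\phi)+o(1)\,,\qquad\pi^{\sigma-2\epsilon}(\phi)\leq\Phi_n(\sigma-4\epsilon)+o(1)\,.
\]
Thus the conditional mean of $\phi$ in the gauge theory lies between $\Phi_n(\sigma+4\epsilon)-o(1)$ and $\Phi_n(\sigma-4\epsilon)+o(1)$.

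Finally, the functions $\Phi_n$ are equicontinuous on compact subsets of $(0,\infty)$. Indeed, by scaling, $\Phi_n(\sigma)$ is the mean of $\phi(\zeta/\sigma)$ in the Gaussian ensemble with condensate $1$ and masses $\sigma\mu_f$. The function $\phi(\zeta/\sigma)$ is continuous in $\sigma$, uniformly in $\zeta$. The derivative of the mean in a mass is a covariance with a sum bounded by $C\sum_j(\zeta_j^2+1)^{-1}$, and \eqref{3.6} controls it.

Cover the support of $\Theta$ by finitely many intervals of length $2\epsilon$. Let $N\to\infty$ and then $\epsilon\to0$. This gives \eqref{3.4} for increasing $\phi$, first with $\sigma_X$ and then with $\Sigma_N$. Increasing functions span a dense subspace of the continuous functions on $[0,\infty]^k$, so \eqref{3.4} holds in general. Equation \eqref{3.5} follows from it and the equicontinuity.\qed

\end{document}
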